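\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Limits of smooth solutions of the Euler equations]{Weak and statistical solutions of the two-dimensional Euler equations as limits of smooth solutions}
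\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closure of the smooth solutions of the unforced incompressible Euler equations on the two-dimensional torus. In the energy norm it consists of all weak solutions that conserve energy. In the weak topology it consists of all subsolutions, and the admissible ones are reached from initial data that converge strongly. Hence every bounded ensemble of energy-conserving weak solutions is a limit of smooth statistical solutions and of Monte Carlo spectral viscosity approximations. Moreover, arbitrarily small perturbations of the flat vortex sheet can produce a linearly growing mixing layer, and the Euler flow is topologically mixing on energy spheres. The proof rests on a shadowing theorem, in which a small Reynolds stress is supplied by one fast vortex dipole whose route is encoded in the initial data.
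\end{abstract}

\maketitle

\section{Introduction}

Incompressible flows at very large Reynolds number are modelled by the Euler equations
\begin{equation}\label{eq:euler}
\partial_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=\bar u .
\end{equation}
We study them without external force on the torus $D=\R^2/\Z^2$, where every smooth datum has a unique global smooth solution. In an experiment or a computation, however, the datum is known only up to an error of small kinetic energy. It is therefore natural to ask what smooth solutions can converge to when only their energy is controlled. This article answers that question.

\subsection{Well-posedness results}
Weak solutions of \eqref{eq:euler} with bounded vorticity are unique \cite{Yud}, and weak solutions exist for vortex sheets of one sign \cite{Del}. A weak solution is called admissible if its energy never exceeds the initial energy. Demmel and Wiedemann \cite{DW} recently showed that every square-integrable datum has such a solution. It is unique for a residual set of data \cite{Lions,Gal}. On the other hand, convex integration \cite{DLS} produces infinitely many admissible solutions for a dense set of data \cite{SW} and for the flat vortex sheet \cite{Sz}. Non-uniqueness with vorticity in $L^p$ has lately been proved for specially constructed data \cite{Coi,Choi,HQSZ}.

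It has remained unclear whether the solutions of convex integration are related to the classical dynamics. Sz\'ekelyhidi and Wiedemann \cite{SW} generate all measure-valued solutions by weak solutions. Buckmaster and Vicol \cite{BV} obtain three-dimensional H\"older continuous Euler flows as limits of weak Navier--Stokes solutions. In both results the approximations are themselves built by convex integration. Shnirelman \cite{Shn} steered flows of equal energy and momentum into one another, but with the help of a small external force.

\subsection{Statistical solutions and numerical schemes}
Statistical solutions \cite{FLM} replace a single flow by a time-dependent probability measure $\mu_t$ on $L^2$. Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} developed this framework for \eqref{eq:euler} and proposed a Monte Carlo spectral viscosity algorithm. They proved convergence along subsequences, provided that the structure functions
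\begin{equation}\label{eq:sf}
S^2_r(\mu_t,T)=\Big(\int_0^T\!\!\int\frac1{|B_r|}\int_{B_r}\|u(\cdot+h)-u\|_{L^2}^2\,dh\,d\mu_t(u)\,dt\Big)^{1/2}
\end{equation}
of the approximations vanish uniformly as $r\to0$. Their computations for the flat vortex sheet suggest that this hypothesis holds, that vanishing perturbations do not lead back to the stationary sheet, and that the statistics are insensitive to the type of perturbation; see also \cite{TBM}. To our knowledge it was not known even whether smooth solutions, with data converging in $L^2$ to the flat sheet, can fail to converge to it.

\subsection{Aims and scope of the current article}
We show that passing to limits of smooth solutions imposes no condition beyond the obvious ones. More precisely, we
\begin{itemize}
\item prove that every admissible weak solution, and more generally every admissible subsolution, is a limit of smooth unforced solutions with strongly convergent data (Theorem \ref{thm:closure});
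\item prove that every smooth flow with a small Reynolds stress and nearly constant energy is shadowed in $L^2$ by an exact solution, with only a logarithmic loss (Theorem \ref{thm:shadow});
\item deduce that smooth statistical solutions can converge to any bounded ensemble of energy-conserving weak solutions, that the decay of \eqref{eq:sf} can fail arbitrarily close to the flat vortex sheet, and that Shnirelman's transitions occur without force (Section \ref{sec:stat}).
\end{itemize}

To shadow a flow, we replace its vorticity by many small vortices and represent its stress by repulsive forces between pairs of them. These forces are exerted by a single fast dipole. It flies from one vortex to the next, is captured there, turns, and is released towards its next target. A topological argument finds an initial datum for which the dipole follows its whole route.

Several ingredients have precedents. Dipoles carry the Reynolds stress in the convex integration scheme of Bru\`e, Colombo and Kumar \cite{BCK}, and Dorsz and Glass \cite{DG} control point vortices by prescribing the motion of one of them. The scattering of a dipole by a vortex is classical \cite{Aref}. Approximate Euler flows are corrected through a boundary value problem in time in \cite{ABC}; we make our boundary value problem solvable by counting eigenvalues, in the spirit of Wegner's estimate \cite{Weg}. The confinement of vortex cores follows ideas of \cite{MP,ISG,Mey}, and the oscillatory step in Section \ref{sec:limits} is a variant of those in \cite{DLS,Cho}.

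The article is organized as follows. Section \ref{sec:limits} states the main theorems and reduces the first to the second. Section \ref{sec:truss} constructs the vortices and the pair forces, and Section \ref{sec:dipole} constructs the dipole. The consequences for statistical solutions are drawn in Section \ref{sec:stat}.

\section{Limits of smooth solutions}\label{sec:limits}

\subsection{Notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(D)$. The space $C_w$ consists of the weakly continuous maps from $[0,T]$ to the divergence-free fields in $L^2$. On bounded sets, convergence in $C_w$ is uniform convergence in $H^{-1}$.

Let $J$ be the rotation by $\pi/2$ and $\nabla^\perp=J\nabla$. Let $G$ be the periodic solution of $\Delta G=\delta_0-1$ with mean zero, and put $K=\nabla^\perp G$ and $K_0(x)=Jx/(2\pi|x|^2)$. Then $K-K_0$ is odd and smooth near the origin, and $K*\omega$ has vorticity $\omega-\int\omega$.

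\subsection{Main results}
We use the Euler--Reynolds system, in which $R$ is a symmetric matrix:
\begin{equation}\label{eq:ER}
\partial_tv+\dv(v\otimes v+R)+\nabla p=0,\qquad\dv v=0 .
\end{equation}

\begin{definition}
A field $v\in C_w$ is a \emph{subsolution of energy $\cE$} if \eqref{eq:ER} holds in distributions for a weak-$*$ measurable family $R_t$ of positive semidefinite matrix-valued measures on $D$, with
\[
\|v(t)\|^2+\tr R_t(D)\le\cE\qquad\text{for a.e. }t .
\]
It is \emph{admissible} if $\cE=\|v(0)\|^2$.
\end{definition}

Admissible weak solutions are the case $R=0$. The mean velocity of an admissible measure-valued solution \cite{DM,BDS} is also an admissible subsolution.

\begin{theorem}\label{thm:closure}
A field $v\in C_w$ is a subsolution of energy $\cE$ if and only if there are smooth solutions $u_n$ of \eqref{eq:euler} with
\[
u_n\to v\ \text{ in }C_w,\qquad\|u_n(0)\|^2\to\cE .
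\]
In that case $u_n(t)\to v(t)$ strongly at every time at which $\|v(t)\|^2=\cE$. In particular:
\begin{enumerate}
\item every admissible subsolution is a limit in $C_w$ of smooth solutions whose initial data converge strongly in $L^2$;
\item the closure of the smooth solutions in $C([0,T];L^2)$ is the set of all weak solutions in $C_w$ with constant energy.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:closure} is a converse to weak--strong uniqueness. Smooth solutions converge in $C_w$ whenever their data converge to $\bar u$ in $L^2$ if and only if $\bar u$ has exactly one admissible subsolution.
\end{remark}

The main work lies in the following result. Norms in $C^2$ are taken in space and time.

\begin{theorem}\label{thm:shadow}
There is an absolute constant $C$ with the following property. Let $\lambda\ge2$ and $\lambda^{-1}\le\epsilon\le1$. Let $(U,R)$ be a smooth solution of \eqref{eq:ER} on $[0,1]\times D$, with no sign condition on $R$, such that
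\[
\|U\|_{C^2}+\|R\|_{C^2}\le\lambda,\qquad
\|R(t)\|_{L^1}+\big|\|U(t)\|^2-\|U(0)\|^2\big|\le\epsilon\quad\text{for all }t.
\]
Then there is a smooth solution $u$ of \eqref{eq:euler} with
\[
\sup_{0\le t\le1}\|u(t)-U(t)\|^2\le C\epsilon\log\lambda .
\]
\end{theorem}

For comparison, the energy estimate for the solution with datum $U(0)$ loses a factor $e^{C\lambda}$.

\begin{proof}[Proof of Theorem \ref{thm:closure}, assuming Theorem \ref{thm:shadow}]
By scaling we take $T=1$.

\step1 Suppose that the $u_n$ exist. A subsequence of $u_n\otimes u_n-v\otimes v$ converges weak-$*$ to a positive semidefinite measure $R_t\,dt$, which shows that $v$ is a subsolution of energy $\cE$. The assertions on strong convergence follow from
\[
\|u_n(t)-v(t)\|^2=\|u_n(0)\|^2-\|v(t)\|^2-2\langle u_n(t)-v(t),v(t)\rangle .
\]
If $\|v(t)\|$ is constant, then $v\in C([0,1];L^2)$ has compact range, so the last term tends to zero uniformly.

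\step2 Conversely, let $v$ be a subsolution. For $\theta<1$, the pair $(\theta v(\theta t),\theta^2R_{\theta t})$ is a subsolution of energy $\cE$ on $[0,1/\theta]$. Mollify its velocity and its momentum flux in space and forward in time. By Jensen's inequality the resulting smooth stress is positive semidefinite. Add to it $c(t)I$, with $c\ge0$ chosen to make the energy inequality an equality. The velocities obtained in this way approximate $v$ in $C_w$. We may therefore assume that $(v,R)$ is smooth, with
\[
R\ge0,\qquad\|v(t)\|^2+\int\tr R(t)\,dx=\cE .
\]
Constants in the rest of this proof depend on $(v,R)$.

\step3 Divide $D$ into $n^2$ squares of side $1/n$. Over the $q$-th square, cut the time axis at the points of $n^{-1}\Z+qn^{-3}$. For each resulting box $Q$ take $\chi_Q\in C_c^\infty(Q;[0,1])$, equal to $1$ at distance at least $n^{-3}/4$ from $\partial Q$, with derivatives of order $k$ of size $O(n^{3k})$. The cuts are staggered, so at every time $\sum\chi_Q^2=1$ outside a set of area $O(n^{-2})$.

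Let $v_Q,R_Q$ be values of $v,R$ in $\overline Q$. Write $R_Q=a_1^2e_1\otimes e_1+a_2^2e_2\otimes e_2$ with $e_2=Je_1$ and $|e_1|=1$, and put $Y_i=n^4e_i\cdot(x-tv_Q)$. Define
\begin{align*}
\psi_Q&=\sqrt2\,n^{-4}(a_2\sin Y_1-a_1\sin Y_2),\qquad P_Q=2a_1a_2\sin Y_1\sin Y_2,\\
A_Q&=-n^{-8}\big(\tfrac14a_1^2\cos2Y_2+\tfrac14a_2^2\cos2Y_1+P_Q\big).
\end{align*}
Differentiation gives
\[
\nabla^\perp\psi_Q\otimes\nabla^\perp\psi_Q-R_Q=\nabla^\perp\otimes\nabla^\perp A_Q-P_QI .
\]
Set $w_Q=\nabla^\perp(\chi_Q\psi_Q)$, $w=\sum w_Q$ and $U_n=v+w$. Uniformly in time, with an error measured in $L^1(D)$,
\begin{equation}\label{eq:ww}
w\otimes w-R=\sum_Q\big(\nabla^\perp\otimes\nabla^\perp(\chi_Q^2A_Q)-\chi_Q^2P_QI\big)+O(1/n).
\end{equation}
The divergence of this sum is a gradient. For the linear terms we have
\[
\partial_tw+\dv(v\otimes w+w\otimes v)=\nabla^\perp\varphi+\dv\sum_Q\big((v-v_Q)\otimes w_Q+w_Q\otimes(v-v_Q)\big),
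\]
where $\varphi=\sum\psi_Q(\partial_t+v_Q\cdot\nabla)\chi_Q=O(1/n)$. The last sum is also $O(1/n)$. Moreover $\nabla^\perp\varphi=\dv(\nabla f+\nabla f^{\mathsf T})$ with $f=\Delta^{-1}\nabla^\perp\varphi$, and $\|\nabla f\|\le\|\varphi\|$.

Thus $U_n$ solves \eqref{eq:ER} with a stress $R_n$ such that $\|R_n(t)\|_{L^1}=O(1/n)$. The $C^2$ norms of $U_n$ and $R_n$ are bounded by a power of $n$. Take the trace in \eqref{eq:ww} and integrate by parts once in $\int\chi_Q^2P_Q$. Since $\|w\|_{H^{-1}}=O(n^{-4})$, we find $\|U_n(t)\|^2=\cE+O(1/n)$.

\step4 Theorem \ref{thm:shadow} now gives smooth solutions with $\sup_t\|u_n-U_n\|^2=O(n^{-1}\log n)$. They have the required properties.
\end{proof}

\section{Point vortices driven by pair forces}\label{sec:truss}

In this section and the next, $(U,R)$ is as in Theorem \ref{thm:shadow}, and $C,c$ denote absolute constants. After a Galilean transformation, which replaces $\lambda$ by a power of itself, we may assume $U=\nabla^\perp\psi$ with $\psi$ periodic and $\int\psi=0$.

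\subsection{Trusses}
Consider $N$ vortices of circulation $\Gamma>0$ at positions $x=(x_1,\dots,x_N)\in(\R^2)^N$. Their free motion is $\Gamma\dot x=-J\nabla H$, where
\[
H(x)=-\Gamma^2\sum_{j<l}G(x_j-x_l).
\]
Let $\cX=\{F\in(\R^2)^N:\sum F_j=0\}$ and $|F|_1=\sum|F_j|$.

The points of $x_j+\Z^2$ are the \emph{sites} of the $j$-th vortex. An \emph{edge} $e$ is a segment of length at most $3$ joining two distinct sites, taken modulo $\Z^2$. Its length $L_e$ is regarded as a function of $x$. The edge is \emph{clear} if all other sites are at distance at least
\[
\eta=N^{-10}
\]
from it. A \emph{truss} is a function $\cL=\sum f_eL_e$ with weights $f_e\ge0$. Its gradient lies in $\cX$ and is a system of repulsive pair forces. A truss is clear if it uses only clear edges.

\begin{lemma}\label{lem:truss}
Let $N$ be large, and let the sites of $x$ be at mutual distance at least $\delta=N^{-3}$.
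\begin{enumerate}
\item For every truss $\cL=\sum f_eL_e$ and every $F\in\cX$ there is a clear truss $\cL'$ with $\nabla\cL'(x)=F$ and
\[
\cL'(x)\le2\cL(x)+C|F-\nabla\cL(x)|_1+CN^{-1}\textstyle\sum f_e .
\]
\item The clear edges connect all vortices. There is a clear truss $\cP$ with $\cP(x)=1$, $\nabla\cP(x)=0$ and $\nabla^2\cP(x)\ge N^{-7}$ on $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each unit vector $e$, a site of the first vortex lies within $1/\sqrt2$ of $x_j-2e$. So for $j\ne1$ the directions of the edges from such sites to $x_j$ have a convex hull containing the disc of radius $1/2$. Hence every $F\in\cX$ is the gradient of a truss with $\sum f_e\le2|F|_1$. The force on the first vortex is automatically correct, since the forces sum to zero.

If a third site lies within $\eta$ of an edge, split the edge at that site. Both pieces are shorter by at least $\delta/2$, and their directions change by at most $2\eta/\delta$. After at most $6/\delta$ generations we have a chain of clear edges whose directions are within $12\eta/\delta^2$ of the original one. The chain is at most twice as long as the edge, and it has at most $6/\delta$ members. The gradient of the length therefore changes by at most $C\eta/\delta^3=C/N$ in the norm $|\cdot|_1$.

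Apply these two operations to $F$, then to the resulting error, and so on. The errors decrease geometrically, which proves (1) for $\cL=0$. For general $\cL$, split its edges and correct the remaining error by this special case.

Connectedness follows because every $F\in\cX$ is represented on clear edges. Let $\cP_0$ be the sum of the lengths of all clear edges, plus a clear truss that cancels the gradient of this sum. Then $\cP_0(x)\le CN^2$. Note that $\nabla^2L_e[\xi,\xi]=(\nabla L_e\cdot J\xi)^2/L_e$. For $\xi\in\cX$, write $J\xi=\sum f_e\nabla L_e$ by (1), with $\sum f_eL_e\le CN^{1/2}|\xi|$. Then
\[
|\xi|^2=\sum f_e\nabla L_e\cdot J\xi\le\Big(\sum f_e^2L_e\Big)^{1/2}\big(\nabla^2\cP_0[\xi,\xi]\big)^{1/2},
\qquad\sum f_e^2L_e\le CN^4|\xi|^2 .
\]
Thus $\cP=\cP_0/\cP_0(x)$ satisfies (2).
\end{proof}

\subsection{The reference motion}

\begin{proposition}\label{prop:ref}
There are a large integer $N\in[\lambda^{10},\lambda^C]$ and a path $\bar x:[0,1]\to(\R^2)^N$, with $\dot{\bar x}\in\cX$ and $|\dot{\bar x}|+|\ddot{\bar x}|\le N^C$, such that the following hold for $\Gamma=4\lambda/N$ and every $t$.
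\begin{enumerate}
\item The sites are at mutual distance at least $N^{-3}$. At least one of the two unit edges from $\bar x_1$ to $\bar x_1+(1,0)$ and to $\bar x_1+(0,1)$ is clear.
\item $\big|2H(\bar x)-\|U\|^2\big|+\big|\Gamma\sum_j\psi(t,\bar x_j)+\|U\|^2\big|\le\epsilon$.
\item There is a clear truss $\cL$ with $\cL(\bar x)\le C\epsilon$ and $\Gamma\dot{\bar x}=J\nabla(\cL-H)(\bar x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Let $\mathring R$ be the trace-free part of $R$. For $e\in S^1$ put
\[
\Sigma(t,x,e)=\pi^{-1}\big((\epsilon^2+4|\mathring R|^2)^{1/2}+2e\cdot\mathring Re\big)\ge0 .
\]
The matrix $\int_{S^1}\Sigma\,e\otimes e\,de$ has trace-free part $\mathring R$. After changing the pressure we may assume that it equals $R$. We have $\iint\Sigma\,de\,dx\le C\epsilon$ and $\|\Sigma\|_{C^2}\le\lambda^C$.

Let $\chi\ge0$ be a rescaled bump function on $[\ell,2\ell]$ with $\int\chi(s)s^2\,ds=2$, and set
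\[
f(t,x,y)=\Sigma\Big(t,\frac{x+y}2,\frac{x-y}{|x-y|}\Big)\chi(|x-y|).
\]
Since $\Sigma$ is even in $e$, the kernel $f$ is symmetric, and Taylor expansion gives
\begin{equation}\label{eq:pair}
\int f\,\frac{x-y}{|x-y|}\,dy=-\dv R(x)+O(\lambda^C\ell),\qquad\iint f\,|x-y|\,dx\,dy\le C\epsilon .
\end{equation}
Fix $\ell=\lambda^{-C}\le1/10$ so small that the error is at most $\epsilon$.

\step2 Put $M=4\lambda$, $\varrho=M+\curl U\in[M/2,3M/2]$ and $w=U-\varrho^{-1}J\dv R$. Taking the curl of \eqref{eq:ER}, we obtain $\partial_t\varrho+\dv(\varrho w)=0$. Also $K*\varrho=U$ and $\int\varrho w=0$.

Choose $X_1(0),\dots,X_N(0)$ independently with density $\varrho(0)/M$ and move them with the velocity $w$. At every time they are independent with density $\varrho(t)/M\le2$. Define
\[
\bar x_j(t)=X_j(t)-\frac1N\sum_l\big(X_l(t)-X_l(0)\big).
\]

Suppose that a kernel $g(t,x,y)$ and its derivative along $\partial_t+w(x)\cdot\nabla_x+w(y)\cdot\nabla_y$ are bounded by $\lambda^C/\dist(x,y)$. Then
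\begin{equation}\label{eq:sample}
\mathbb E\sup_t\Big|\Gamma\sum_{l\ne j}g(t,X_j,X_l)-\int g(t,X_j,y)\varrho(t,y)\,dy\Big|\le\lambda^CN^{-1/3}.
\end{equation}
Indeed, given $X_j$, the summands and their time derivatives are independent in $l$, with $L^{3/2}$ norms at most $\lambda^C$. Apply the inequality $\mathbb E|\sum Y_l|^{3/2}\le2\sum\mathbb E|Y_l|^{3/2}$ for independent centred variables \cite{vBE}, and use $\sup|Y|\le|Y(0)|+\int|\dot Y|$.

Let $\cL_0$ be the truss with weights $\Gamma^2f(t,X_j,X_l)/(\varrho(X_j)\varrho(X_l))$ for $j<l$. We apply \eqref{eq:sample} to $K$, $G$, $w(t,y)$, $\psi(t,y)$, and the integrands of \eqref{eq:pair} divided by $\varrho(x)\varrho(y)$. Double sums are treated by applying it twice. Take $N$ to be a large power of $\lambda$. With probability at least $3/4$, for all $t$, statement (2) holds and
\[
\cL_0(\bar x)\le C\epsilon,\qquad|F-\nabla\cL_0(\bar x)|_1\le C\epsilon,\qquad\text{where }F=\nabla H(\bar x)-\Gamma J\dot{\bar x}\in\cX .
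\]
Here we used that $F_j$ is approximated by $\Gamma J(U-w)(X_j)=-\Gamma(\varrho^{-1}\dv R)(X_j)$.

\step3 The sum $Y=\sum_{j\ne l}\dist(X_j,X_l)^{-1}$ satisfies $|\dot Y|\le\lambda^CY$. Hence $\mathbb E\sup_tY\le\lambda^CN^2$, and the separation in (1) fails with probability at most $\lambda^C/N$.

Assume that the separation holds. If both unit edges pass within $2\eta$ of other sites, then these sites belong to two different vortices. At a fixed time this has probability at most $CN^2\eta^2$. A union bound over $\lambda^C/\eta$ equally spaced times shows that both edges are blocked at some time with probability at most $\lambda^CN^2\eta$.

For large $N$ some realization therefore has all the stated properties of Steps 2 and 3. The weights of $\cL_0$ sum to at most $C\epsilon/\ell$, so Lemma \ref{lem:truss}(1) gives (3).
\end{proof}

\subsection{The linearized problem}
The reference motion may be very unstable. The next lemma allows us to avoid initial value problems.

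\begin{lemma}\label{lem:linear}
Let $\Lambda\ge\dim\cX$. Let $A(t),W(t)$ be measurable symmetric maps of $\cX$ with $|A|\le\Lambda$ and $\Lambda^{-1}\le W\le\Lambda$. There is $\vartheta\in[0,1]$ such that, for each bounded $g$, the problem
\[
\dot\xi=J(A+\vartheta W)\xi+g,\qquad\xi(0)=\xi(1),
\]
has a unique solution, and $\|\xi\|_{L^\infty}\le\Lambda^C\|g\|_{L^\infty}$.
\end{lemma}

\begin{proof}
The operator $\mathcal B=W^{-1/2}(-J\partial_t-A)W^{-1/2}$, with domain $W^{1/2}H^1_{\rm per}$, is self-adjoint on $L^2(0,1;\cX)$. If $\varphi$ lies in its spectral subspace for $[0,1]$, then $\xi=W^{-1/2}\varphi$ satisfies $\|\dot\xi\|_{L^2}\le2\Lambda\|\xi\|_{L^2}$. If $\xi\ne0$, it therefore has a nonzero Fourier coefficient of frequency at most $2\Lambda$. So this subspace has dimension at most $C\Lambda^2$, and some $\vartheta\in[1/4,3/4]$ is at distance at least $c\Lambda^{-2}$ from the spectrum.

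The problem is equivalent to $(\mathcal B-\vartheta)W^{1/2}\xi=-W^{-1/2}Jg$. This bounds $\xi$ in $L^2$, and the equation then bounds it in $H^1$.
\end{proof}

\section{Shadowing with a single dipole}\label{sec:dipole}

\subsection{Vortex cores}
Fix a smooth, radial, non-increasing probability density $\phi$ supported in the unit disc. A \emph{system of cores of radius $r$} consists of finitely many circulations $\Gamma_a$ and densities $\omega_a(t)$ on $\R^2$. The densities start as translates of $r^{-2}\phi(\cdot/r)$ and are transported by
\[
u=\sum\Gamma_aK*\omega_a .
\]
At finitely many times, called \emph{resets}, we allow each $\omega_a$ to be translated rigidly. Between resets, $u$ is a smooth solution of \eqref{eq:euler}. The centres are $z_a=\int x\,\omega_a\,dx$.

\begin{lemma}\label{lem:cores}
Suppose that $\Lambda\ge2$ bounds the number of cores, the number of resets, the length of the time interval, the numbers $|\Gamma_a|^{\pm1}$, and the reciprocals of the distances in $D$ between the centres. If $r\le\Lambda^{-C}$, then each $\omega_a$ stays supported within $r^{1/3}$ of $z_a$. Between resets,
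\[
\Big|\dot z_a-\sum_{b\ne a}\Gamma_bK(z_a-z_b)\Big|\le\Lambda^Cr^{1/3}.
\]
\end{lemma}

The proof is given in Appendix \ref{app}.

\subsection{The itinerary}
Take $N,\Gamma,\bar x$ from Proposition \ref{prop:ref}. Choose $\sigma=C\epsilon$ larger than the oscillation of $H(\bar x)$, and larger than $\cL(\bar x)+\epsilon$ for all the trusses in (3). Put
\[
\gamma=\sqrt{2\pi\sigma},\quad\beta=\Gamma/\gamma\le N^{-1/2},\quad\kappa=N^{-b_1},\quad h=\kappa^2,\quad d=\kappa^{10},\quad r=d^{\,b_2},
\]
where $b_1,b_2$ are large absolute integers. We write $O_*(q)$ for a quantity bounded by $N^Cq$, with $C$ independent of $b_1,b_2$. We choose $b_1$ so that $\kappa$ dominates all such factors $N^C$.

We use $N$ cores of circulation $\Gamma$ with centres $x$, and two cores of circulations $\pm\gamma$ with centres
\[
z_\pm=m\pm JE/2 .
\]
This dipole travels in the direction of $E$ with speed $\gamma/(2\pi|E|)$, and its interaction energy is $\sigma\log|E|$. A flight along an edge $e$ takes the time $\gamma|E|L_e/\sigma$. We shall see that it displaces $x$ by $\Gamma^{-1}\gamma|E|J\nabla L_e$.

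Divide $[0,1]$ into \emph{slots} $[kh,(k+1)h)$ and put $\bar x^k=\bar x(kh)$. At this configuration, let $\cL^k$ and $\cP^k$ be the trusses of Proposition \ref{prop:ref} and Lemma \ref{lem:truss}(2). Let $L^k\equiv1$ be the length of a clear unit edge. For $\vartheta\in[0,1]$ define
\begin{gather*}
\sum_ef^k_eL_e=\cL^k+\vartheta\epsilon\cP^k+\big(\sigma-\cL^k(\bar x^k)-\vartheta\epsilon\big)L^k,\\
\cK^k(x)=e^{(H(\bar x^k)-H(x))/\sigma}\sum_ef_e^kL_e(x).
\end{gather*}
The function $\cK^k$ is invariant under common translations. Its derivatives up to order three are $O_*(1)$ within distance $2\kappa$ of $\bar x^k$, and
\begin{equation}\label{eq:K}
\cK^k(\bar x^k)=\sigma,\qquad J\nabla\cK^k(\bar x^k)=\Gamma\dot{\bar x}(kh),\qquad\nabla^2\cK^k(\bar x^k)=\Gamma(A^k+\vartheta W^k).
\end{equation}
Here $A^k$ is independent of $\vartheta$ and $W^k=\epsilon\Gamma^{-1}\nabla^2\cP^k(\bar x^k)$. We fix $\vartheta$ by applying Lemma \ref{lem:linear}, with $\Lambda=N^C$, to these piecewise constant matrices. Put $B^k=J(A^k+\vartheta W^k)$.

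Let $d_k=d\,e^{(H(\bar x^0)-H(\bar x^k))/\sigma}$. For each clear edge of $\bar x^k$ choose a positive even integer $n_e^k$ with
\[
\big|n_e^k-hf_e^k/(\gamma d_k)\big|\le2 .
\]
The clear edges connect all vortices. So there is a closed walk from the first vortex that traverses each of them $n_e^k$ times, and it has $O_*(h/d)$ steps. Concatenate these walks and lift them to the plane. This gives a sequence of sites $p_0,p_1,\dots,p_{n_*}$, to which we append $p_{n_*+1}=p_{n_*-1}$.

From now on $p_n$ moves with the actual centre of its vortex. \emph{Step $n$} of the itinerary is the flight to the target $p_n$ and the turn there. Let $\Theta_n^*\in[\pi,3\pi)$ be the angle from $p_n-p_{n-1}$ to $p_{n+1}-p_n$, modulo $2\pi$, evaluated at $\bar x^k$ for the slot $k$ of that step.

\subsection{The flow with resets}
We identify $\R^2$ with $\mathbb C$, so that $J=\ii$. During step $n$ put
\[
\zeta=\zeta_1+\ii\zeta_2=\frac{m-p_n}E,\qquad ds=\frac{\gamma\,dt}{2\pi|E|^2}.
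\]
The step ends when $|E|\zeta_1$ first equals $\eta/4$. The \emph{aim} at its start is $\alpha_n=\arg(-\zeta)$. A step is begun only if
\begin{equation}\label{eq:ready}
\Big|m-p_{n-1}-\frac\eta4\frac E{|E|}\Big|\le h,\qquad|\alpha_n|\le h .
\end{equation}
These inequalities imply that $E/|E|$ is the direction of $p_n-p_{n-1}$, up to $O_*(h)$.

The unknowns are $(\alpha,y)$, where $|\alpha|\le h$ and $y=(y^k)_{0\le k<1/h}$, with $y^k\in\cX$ and $|y^k|\le\kappa$. They form a compact convex set $\mathcal D$. Initially we take
\begin{gather*}
x=\bar x^0+y^0,\qquad m=p_0+\frac\eta4\frac{p_1-p_0}{|p_1-p_0|},\qquad\alpha_1=\alpha,\\
H(x)+\sigma\log|E|=H(\bar x^0)+\sigma\log d .
\end{gather*}
When the last step of slot $k$ ends, let $\tilde y^{k+1}$ be the orthogonal projection of $x-\bar x^{k+1}$ onto $\cX$. Unless $k$ is the last slot, we then perform a reset:
\begin{itemize}
\item translate the $N$ cores by the components of $y^{k+1}-\tilde y^{k+1}$;
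\item translate the dipole together with the site it has just left;
\item rescale $E$ so that $H(x)+\sigma\log|E|$ is unchanged.
\end{itemize}
The reset does nothing if $y^{k+1}=\tilde y^{k+1}$.

We use a continuity argument. In step $n$ of slot $k$, assume that
\begin{equation}\label{eq:boot}
\begin{gathered}
|x-\bar x^k|\le2\kappa,\qquad d/10\le|E|\le10d,\qquad|\zeta\pm\ii/2|\ge c_0,\\
|m-p|\ge\eta/8\quad\text{for all sites }p\ne p_n,
\end{gathered}
\end{equation}
and that the elapsed time is at most $1/d$. Here $c_0$ is a small absolute constant. Lemma \ref{lem:cores} applies with $\Lambda=C/d$, and we choose $b_2$ so that its error is at most $d^{10}$.

The Hamiltonian $\cH=-\sum_{a<b}\Gamma_a\Gamma_bG(z_a-z_b)$ of all $N+2$ centres then drifts by $O_*(d^8)$. It also changes by $O_*(d)$ at each of at most $1/h$ resets. Expanding $\cH$, we obtain
\begin{equation}\label{eq:size}
\log\frac{|E|}d=\frac{H(\bar x^0)-H(x)}\sigma+O\Big(\frac\beta{1+|\zeta|}\Big)+O_*(d^{1/2}).
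\end{equation}
This improves the second condition in \eqref{eq:boot}.

\subsection{Capture and release}
Let $S\in(0,\infty]$ be the $s$-time between the first instants of the step at which $\zeta_1=-3$ and $\zeta_1=3$.

\begin{lemma}\label{lem:step}
Suppose that step $n$ starts with \eqref{eq:ready}. Until it ends, or until the $s$-time $21/\beta$ has passed after $\zeta_1=-3$ without $\zeta_1$ reaching $3$, the last two conditions in \eqref{eq:boot} improve. During that period $x$ moves by $O_*(d)$. If $S\le21/\beta$, the step ends by a transversal crossing, and the following hold.
\begin{enumerate}
\item[(a)] $\arg E$ increases by $\Theta=\beta S+O(\beta)$.
\item[(b)] $\arg(\zeta-\ii/2)$ changes by $\iota\pi+O_*(h)$ for an odd integer $\iota$. If $\alpha_n=\pm h$, then $\iota=\pm1$ and $S\le8$.
\item[(c)] If $\Theta\ge1$, the first inequality of \eqref{eq:ready} holds for step $n+1$.
\item[(d)] Let $E$ and $L=|p_n-p_{n-1}|$ denote initial values, and let $E^+$ be the final value of $E$. The duration and the displacements satisfy
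\begin{align*}
\Delta t&=\sigma^{-1}\gamma|E|\,(L+O_*(h)),\\
\Gamma\Delta x_j&=-\Delta t\,J\nabla_jH(x)+\gamma J(E-E^+)\mathbf 1_{\{p_n\in x_j+\Z^2\}}+O_*(d^2).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 The points $z_\pm$ and $q=p_n$ move by their planar interaction, plus a field $u^{\rm ext}$, plus errors $O(d^{10})$. By \eqref{eq:boot}, $u^{\rm ext}$ and its gradient are $O_*(1)$ within distance $\eta/20$ of $m$ and of $q$. With a prime for $d/ds$, the planar interaction alone gives
\[
\frac{m'}E=1+\frac{\ii\beta\bar\zeta}{\bar\zeta^2+1/4},\qquad\frac{q'}E=\frac1{\bar\zeta^2+1/4},\qquad\frac{E'}E=\frac{\ii\beta}{\bar\zeta^2+1/4}.
\]
Including the remaining terms, we get
\begin{equation}\label{eq:zeta}
\zeta'=1-\frac{1-2\beta\zeta_2}{\bar\zeta^2+1/4}+O_*\big(d^2(1+|\zeta|)\big),\qquad
\frac{E'}E=\frac{\ii\beta}{\bar\zeta^2+1/4}+O_*(d^2).
\end{equation}
The planar interaction conserves $\Gamma q+\gamma JE$, so
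\begin{equation}\label{eq:impulse}
\frac d{dt}(\Gamma q+\gamma JE)=\Gamma u^{\rm ext}(q)+O_*(d).
\end{equation}

\step2 For $3\le|\zeta|\le C/d$ we have $|\zeta'-1|\le1/4$. Hence $\zeta_1$ increases through $-3$, and it keeps increasing if it reaches $3$. Both crossings are transversal. If the orbit misses the disc $|\zeta|\le3$, then $S\le8$. If it meets the disc, then $|\zeta_2|\le5$ while $|\zeta_1|\le3$.

Call a part of the orbit \emph{outer} if $|\zeta_1|\ge3$ on it, or if the whole orbit misses the disc. Integrating \eqref{eq:zeta} over the outer parts gives the following bounds.
\begin{itemize}
\item $\log E$ varies by $O(\beta)$ there.
\item $\log E$ varies by $O_*(d^{1/2})$ on each of the two parts where $|\zeta_1|\ge d^{-1/2}$.
\item $\zeta_2$ varies by $O_*(d^{-1/2})$ during the whole step.
\end{itemize}
Initially $\zeta_2=O(h/d)$. So $m$ stays within $O_*(h)$ of the edge, moving away from $p_{n-1}$, as long as $\zeta_1\le-d^{-1/2}$. Afterwards $|m-q|\le\eta/4+O_*(h)$. Since the edge is clear at $\bar x^k$, the last condition in \eqref{eq:boot} improves.

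The point $\zeta$ starts within an angle $O_*(h)$ of the negative real axis. If the step ends, $\zeta$ is then equally close to the positive axis. This proves the first part of (b). If $\alpha_n=\pm h$, then initially $\mp\zeta_2\ge cN^{-3}h/d$, which far exceeds the variation of $\zeta_2$. The orbit thus passes below or above the disc, respectively, which proves the rest of (b).

\step3 Suppose that the orbit meets the disc, so that $|\zeta|\le6$ while $|\zeta_1|\le3$. The function
\[
\Psi(\zeta)=\log\frac{|\zeta-\ii/2|}{|\zeta+\ii/2|}-\frac1{2\beta}\log(1-2\beta\zeta_2)
\]
has gradient $\ii(1-2\beta\zeta_2)^{-1}$ times the leading vector field in the equation for $\zeta$. It is therefore conserved up to $O_*(d^2)$ for an $s$-time $21/\beta$. It is bounded by an absolute constant when $|\zeta_1|=3$, and so is its second term for $|\zeta|\le6$. Hence $|\zeta\pm\ii/2|\ge2c_0$ if $c_0$ is small.

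In this region \eqref{eq:zeta} also gives
\[
(\arg E)'=\beta(1-\zeta_1')+O(\beta^2).
\]
Together with Step 2 this proves (a). If $\Theta\ge1$, the orbit has met the disc. Then $|E|\zeta_2=O_*(d^{1/2})$ at the end of the step, which proves (c).

\step4 The part of the step with $|\zeta_1|\le d^{-1/2}$ takes the physical time $O_*(d^{3/2})$. On the rest, \eqref{eq:zeta} gives
\[
\frac d{dt}\big(|E|\zeta_1\big)=\frac\gamma{2\pi|E|}\big(1+O_*(d^{1/2})\big).
\]
So the step lasts $O_*(d)$, and its final crossing is transversal. The dipole induces a velocity $O_*(d)$ at the sites other than $q$. With \eqref{eq:impulse}, this shows that $x$ moves by $O_*(d)$ and gives the formula for $\Delta x_j$.

By \eqref{eq:size}, $|E|$ is constant up to a factor $1+O_*(d^{1/2})$ where $|\zeta_1|\ge d^{-1/2}$. The quantity $|E|\zeta_1$ increases in total by $L+O_*(h)$. This gives the formula for $\Delta t$.
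\end{proof}

Now consider slot $k$, and let $x^k$ be the configuration at its start. Since it has $O_*(h/d)$ steps, $x=x^k+O_*(h)$ throughout. Suppose that all its steps are completed, and sum (d) over them. Each flight contributes $\gamma JE$ at its endpoint and $-\gamma JE$ at its starting point, apart from boundary terms of size $O_*(d)$. By \eqref{eq:ready} this contribution is $\gamma|E|J\nabla L_e+O_*(hd)$. By \eqref{eq:size}, at the start of each step
\[
|E|=d_k\,e^{(H(\bar x^k)-H(x^k))/\sigma}(1+O_*(h)).
\]
From the choice of $n_e^k$ we conclude that the displacement and duration of the slot are
\begin{equation}\label{eq:slot}
\Gamma\Delta x=hJ\nabla\cK^k(x^k)+O_*(h^2),\qquad\Delta t=\frac h\sigma\cK^k(x^k)+O_*(h^2).
\end{equation}

Since $\nabla\cK^k\in\cX$, the mean of the $x_j$ drifts by $O_*(h)$ over all slots. Thus $x^k$ equals $\bar x^k+y^k$ up to a common translation of size $O_*(h)$. This improves the first condition in \eqref{eq:boot}, and the elapsed time is $O_*(1)$. The continuity argument is now closed.

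Finally, \eqref{eq:K}, \eqref{eq:slot} and $|y^k|^2\le h$ give
\begin{equation}\label{eq:rec}
\tilde y^{k+1}=y^k+hB^ky^k+O_*(h^2).
\end{equation}

\subsection{Proof of Theorem \ref{thm:shadow}}

\step1 We first define the outcome of step $n$. If $S\le21/\beta$, the step ends, and we perform the reset if one is due. The new aim satisfies
\[
\alpha_{n+1}\equiv\Theta_n^*-\Theta+O(\eta N^3)+O_*(\kappa)\pmod{2\pi}.
\]
We take the determination of $\alpha_{n+1}$ that lies within distance $1$ of $\Theta_n^*-\Theta$. The step
\begin{itemize}
\item is \emph{passed} if $S\le20/\beta$, $\iota=1$ and $|\alpha_{n+1}|\le h$;
\item \emph{fails with sign $+$} if $S\le20/\beta$, $\iota=1$ and $\alpha_{n+1}>h$;
\item \emph{fails with sign $-$} in all other cases.
\end{itemize}
After a failure we stop. After a pass we have $\Theta\ge1$, so \eqref{eq:ready} holds by (c) and we continue. Lemma \ref{lem:step}(a),(b) and $\Theta_n^*\ge\pi$ show that
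\begin{equation}\label{eq:edge}
\text{if }\alpha_n=\pm h,\text{ then step $n$ fails with sign }\pm .
\end{equation}

\step2 Let $\mathcal O_\pm\subset\mathcal D$ be the sets of parameters that fail at some step with sign $\pm$. They are disjoint, and by \eqref{eq:edge} they contain the faces $\{\alpha=\pm h\}$. We claim that they are open in $\mathcal D$.

Smooth Euler flows depend continuously on their data, and all our crossings are transversal. So the state at the start of step $n$ is continuous on the set of parameters that pass the earlier steps. On this set the condition $S>20/\beta$ is open. Where $S<21/\beta$, the quantities $S$ and $\alpha_{n+1}$ are continuous and $\iota$ is locally constant. If $S=20/\beta$, then $\alpha_{n+1}<-h$ by (a). Hence each kind of failure at step $n$ is relatively open.

Let a parameter fail at step $n$. Parameters arbitrarily close to it can fail at an earlier step $n'$ only if its own aim is $\alpha_{n'+1}=\pm h$, and they then fail with sign $\pm$. By \eqref{eq:edge} the given parameter fails with that same sign. This proves the claim. The set
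\[
\mathcal Z=\mathcal D\setminus(\mathcal O_+\cup\mathcal O_-)
\]
of parameters that pass every step is therefore closed.

\step3 On $\mathcal Z$ define $g^k\in\cX$ by
\[
\tilde y^{k+1}=e^{hB^k}y^k+\int_0^he^{\tau B^k}d\tau\;g^k .
\]
These vectors depend continuously on the parameters, and $g^k=O_*(h)$ by \eqref{eq:rec}. Let $\xi$ be the periodic solution from Lemma \ref{lem:linear} of the equation that reads $\dot\xi=B^k\xi+g^k$ on slot $k$. Put $\mathcal F(\alpha,y)=(\xi(kh))_k$. Its components are $O_*(\kappa^2)$, hence of norm at most $\kappa$.

By Tietze's theorem, $\mathcal F$ extends continuously to $\mathcal D$ with the same bound. Let $\Pi$ be the projection onto $[-h,h]$. Brouwer's theorem gives a fixed point $P=(\alpha,y)$ of
\[
P\mapsto\Big(\Pi\big(\alpha-\dist(P,\mathcal D\setminus\mathcal O_+)+\dist(P,\mathcal D\setminus\mathcal O_-)\big),\ \mathcal F(P)\Big).
\]
If $P\in\mathcal O_\pm$, the first component forces $\alpha=\mp h$, and then $P\in\mathcal O_\mp$. This is impossible, so $P\in\mathcal Z$. Now $y^k=\xi(kh)$ implies $\tilde y^{k+1}=\xi((k+1)h)=y^{k+1}$ at every reset. All resets are trivial, and $u$ is a smooth solution of \eqref{eq:euler}.

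\step4 Computing the conserved energy at time zero, we obtain
\[
\|u\|^2\le2H(\bar x^0)+C(N\Gamma^2+\gamma^2)\log(1/r)+O_*(\kappa)\le\|U(0)\|^2+C\epsilon\log\lambda .
\]
By \eqref{eq:K} and \eqref{eq:slot}, slot $k$ starts at a time $t_k=kh+O_*(\kappa)$. Lemma \ref{lem:cores}, \eqref{eq:boot} and Proposition \ref{prop:ref}(2) give
\[
\langle u(t_k),U(kh)\rangle=-\sum_a\Gamma_a\int\psi(kh,x)\,\omega_a(t_k,x)\,dx=\|U(kh)\|^2+O(\epsilon).
\]
By \eqref{eq:euler}, the function $\langle u(t),U(\tau)\rangle$ is Lipschitz in $(t,\tau)$ with constant $\lambda^C$. Hence $\langle u(t),U(t)\rangle=\|U(t)\|^2+O(\epsilon)$ for all $t\in[0,1]$. Therefore
\[
\|u(t)-U(t)\|^2=\|u\|^2-\|U(t)\|^2+O(\epsilon)\le C\epsilon\log\lambda .\qed
\]

\section{Statistical solutions and their stability}\label{sec:stat}

\subsection{Limits of smooth ensembles}
Let $\mathcal W$ be the set of weak solutions $u\in C_w$ with $\|u(t)\|=\|u(0)\|$ for a.e.\ $t$. We give it the metric
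\[
\|u(0)-u'(0)\|+\int_0^T\|u(t)-u'(t)\|\,dt .
\]
As in \cite{LMP}, statistical solutions are compared in the metric $d_T(\mu_t,\mu_t')=\int_0^TW_1(\mu_t,\mu'_t)\,dt$, where $W_1$ is the Wasserstein distance on $L^2$.

\begin{corollary}\label{cor:stat}
Let $P$ be a Borel probability measure on $\mathcal W$ with bounded support, and let $\mu_t$ be the law of $u(t)$. There are probability measures $\bar\mu^n$, each supported on finitely many smooth fields, such that
\[
W_1(\bar\mu^n,\mu_0)\to0,\qquad d_T(\mu^n_t,\mu_t)\to0,
\]
where $\mu_t^n$ is the image of $\bar\mu^n$ under the Euler flow. The same holds if $\mu^n_t$ is obtained from $\bar\mu^n$ by the Navier--Stokes equations with sufficiently small viscosity $\nu_n>0$. It also holds, almost surely, for the Monte Carlo spectral viscosity algorithm of \cite{LMP} with sufficiently many modes and samples.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:closure}, smooth solutions are dense in the separable space $\mathcal W$. So $P$ is a Wasserstein limit of measures supported on finitely many smooth solutions. Their time marginals have the required properties.

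For a fixed smooth datum, the Navier--Stokes and spectral viscosity approximations converge to the Euler solution in $C([0,T];L^2)$. This follows from consistency, the energy inequality and weak--strong uniqueness \cite{BDS}. For fixed $n$ there are only finitely many data. The law of large numbers and the Borel--Cantelli lemma then deal with the sampling.
\end{proof}

\subsection{Flat vortex sheet}
For $x_2\in[0,1]$ put $s(x_2)=\frac14-|x_2-\frac12|$. The flat vortex sheet is the stationary solution $\bar u=(\operatorname{sgn}s,0)$.

\begin{corollary}\label{cor:sheet}
Let $0<c\le1$ and $T=1/4$, and put $V=\max\{-1,\min\{1,s/(ct)\}\}$. There are smooth solutions $u_n$ of \eqref{eq:euler} with
\[
u_n(0)\to\bar u\ \text{ in }L^2,\qquad u_n\to(V,0)\ \text{ in }C_w,\qquad\|u_n(t)-\bar u\|^2\to4ct .
\]
Moreover, $\liminf_nS_r^2(\delta_{u_n(t)},T)\ge\sqrt{c/6}$ for every $r>0$.
\end{corollary}

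\begin{proof}
We use the mixing profile of \cite{Sz}. Set $v=(V,0)$ and
\[
R_{11}=R_{22}=-p=\tfrac12(1-V^2),\qquad R_{12}=-\tfrac c2(1-V^2)s'(x_2).
\]
Then \eqref{eq:ER} holds, $R\ge0$, and $|v|^2+\tr R=1$. Theorem \ref{thm:closure} gives the $u_n$, and $\|u_n(t)-\bar u\|^2\to2\int(1-|V|)=4ct$.

Let $\mathcal A_r$ be the operator of averaging over discs of radius $r$. It is a compact contraction on $L^2$. The time integrand in \eqref{eq:sf} equals $2\|u_n\|^2-2\langle u_n,\mathcal A_ru_n\rangle$. Its limit is at least $2(1-\|v(t)\|^2)=\frac{16}3ct$, and we integrate this over $[0,1/4]$.
\end{proof}

The same conclusions hold for sufficiently resolved spectral viscosity approximations of the $u_n$. Thus strong convergence of the initial laws does not imply the uniform decay of the structure functions, even at the flat sheet.

Compact limits are not unique either. By \cite{Sz}, for some $T>0$ the set $\mathcal W$ contains infinitely many solutions with datum $\bar u$. By Corollary \ref{cor:stat}, every law on these solutions is the limit produced by some vanishing smooth random perturbation of the flat sheet.

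\subsection{Mixing on energy spheres}

\begin{corollary}\label{cor:mix}
Let $u^0,u^1\in L^2$ be divergence-free with mean zero and $\|u^0\|=\|u^1\|$, and let $\epsilon>0$. For every sufficiently large $T$ there is a smooth solution of \eqref{eq:euler} with
\[
\|u(0)-u^0\|+\|u(T)-u^1\|<\epsilon .
\]
\end{corollary}

\begin{proof}
We may assume that $u^0,u^1$ are smooth. Let $v$ be the Navier--Stokes solution with viscosity $\nu\le1$ and datum $u^0$. Its energy decays to zero, and $\|\nabla v(t)\|\le\|\nabla u^0\|$. Take a cutoff $\chi(t)$ that equals $1$ until $\|v\|\le\nu$ and vanishes one unit of time later. Then $\chi v$ solves \eqref{eq:ER} with the stress
\[
R^0=(\chi-\chi^2)v\otimes v-\nabla f-\nabla f^{\mathsf T},\qquad f=\nu\chi v+\chi'\Delta^{-1}v .
\]
Its $L^1$ norm is $O(\nu)$. Replacing it by $R^0+|R^0|I$, we obtain a subsolution of energy $\|u^0\|^2+O(\nu)$ that vanishes for large times.

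Do the same for $-u^1$, apply the symmetry $v(t)\mapsto-v(T-t)$, and join the two subsolutions. Theorem \ref{thm:closure} gives smooth solutions for which $\|u_n(0)-u^0\|^2$ and $\|u_n(T)-u^1\|^2$ have limits of size $O(\nu)$. It remains to choose $\nu$ small.
\end{proof}

In particular, every nonzero steady flow of mean zero is unstable in the energy norm under the unforced dynamics.

\section{Discussion}

We have characterized the limits of smooth two-dimensional Euler flows under an energy bound. The solutions of convex integration are among them, and so are all admissible subsolutions. An admissibility criterion that accepts smooth solutions and is closed under strong $L^2$ limits must therefore accept every weak solution of constant energy. For statistical solutions this means that any theorem of uniqueness or stability near the flat vortex sheet must restrict the perturbations by more than their energy.

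The results have clear limits. Our perturbations are finely tuned, and their vorticity is not bounded in $L^1$. We prove nothing about the particular random perturbations computed in \cite{LMP}, about uniqueness in Delort's class, or about the vanishing viscosity limit from one fixed datum. The proof also relies on planar vortex dynamics. Corollary \ref{cor:sheet} extends to three dimensions by adding a dummy variable, but the three-dimensional analogue of Theorem \ref{thm:closure} is left open.

\appendix

\section{Proof of the confinement of cores, Lemma \ref{lem:cores}}\label{app}

Put $\rho=r^{1/3}$. By continuity it suffices to assume that all supports lie within $\rho$ of their centres, and to improve this to $0.9\rho$. The equation for the centres then follows by Taylor expansion, because the self-interaction is odd and integrates to zero.

\step1 Fix a core $\omega=\omega_a$ and use coordinates centred at $z_a(t)$, so that $\int x\,\omega=0$. In these coordinates $\omega$ is transported by
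\[
\Gamma_a\big(K_0*\omega+\nabla^\perp\Phi+\varpi(t)\big),\qquad\varpi=-\int\nabla^\perp\Phi\;\omega .
\]
Here $\Gamma_a\Phi$ is the stream function of the other cores and of the periodic correction to the self-interaction, with its affine part at $0$ removed.

For a smooth function $\varphi$ and a density $\omega_b\ge0$, antisymmetry of $K_0$ gives
\begin{equation}\label{eq:sym}
\Big|\int\nabla\varphi\cdot(K_0*\omega_b)\,\omega_b\Big|\le C\|\nabla^2\varphi\|_{L^\infty}\Big(\int\omega_b\Big)^2 ,
\end{equation}
where the norm is taken on a disc containing the support. So the fast rotation inside the cores does not enter the time derivative of $\Phi$. On the disc $|x|\le\rho$ we obtain
\[
|\nabla^2\Phi|\le\Lambda^C,\qquad|\Phi|+|\partial_t\Phi|\le\Lambda^C|x|^2 .
\]
A reset leaves $\omega$ unchanged in these coordinates, and it changes $\Phi$ by at most $\Lambda^C|x|^2$. There are at most $\Lambda$ resets, so they obey the same bounds as the terms with $\partial_t\Phi$ below. We include them in those terms.

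\step2 Let $I=\sup_t\int|x|^2\omega$. A direct computation gives
\[
\frac d{dt}\Big(\frac1{4\pi}\iint\log|x-y|\,\omega(x)\omega(y)+\int\Phi\,\omega\Big)=\int\partial_t\Phi\;\omega .
\]
Hence $\iint\log|x-y|\,\omega\omega$ exceeds its initial value by at most $\Lambda^CI$.

Let $F_t(\tau)=\iint_{|x-y|\ge\tau}\omega\omega$. Since $\omega(t)$ is a rearrangement of the radial non-increasing function $\omega(0)$, the Riesz rearrangement inequality \cite{LL} gives $F_t\ge F_0$. Moreover $F_0(\tau)=0$ for $\tau\ge2r$. The excess above equals $\int_0^\infty(F_t-F_0)\,d\tau/\tau$, so $F_t(6r)\le\Lambda^CI$. Consequently
\[
\int|x|^2\omega=\frac12\iint|x-y|^2\,\omega\omega\le18r^2+\Lambda^C\rho^2I .
\]
For small $r$ this gives $I\le36r^2$, and then $|\varpi|\le\Lambda^Cr$.

\step3 The function $q=|x|e^{2\pi\Phi}=|x|(1+O(\Lambda^C\rho^2))$ is constant along the field $K_0+\nabla^\perp\Phi$, and $|\partial_tq|\le\Lambda^Cr$. For $1\le j\le5$, let $\omega^j$ be the restriction of $\omega$ to $|x|\ge j\rho/10$, and let $m_j=\sup_t\int\omega^j$. Step 2 gives $m_j\le Cr^{4/3}$. Expand $K_0(x-y)$ to second order in $y$ and use $\int y\,\omega=0$. For $|x|\ge(j+\frac14)\rho/10$ this yields
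\begin{equation}\label{eq:far}
|K_0*(\omega-\omega^j)(x)-K_0(x)|\le C\big(I/\rho^3+m_j/\rho\big)\le Cr .
\end{equation}

Let $\varphi$ be a smooth function of $q$ that rises from $0$ to $1$ between $q=(j+\frac13)\rho/10$ and $q=(j+\frac23)\rho/10$. In $\frac d{dt}\int\varphi\,\omega$, we use \eqref{eq:far} for the field of $\omega-\omega^j$ and \eqref{eq:sym} for the field of $\omega^j$. This gives
\[
\Big|\frac d{dt}\int\varphi\,\omega\Big|\le\Lambda^C\Big(\frac r\rho\,m_j+\frac{m_j^2}{\rho^2}\Big)\le\Lambda^Cr^{2/3}m_j .
\]
The integral vanishes initially, so $m_{j+1}\le\Lambda^Cr^{2/3}m_j$. After four iterations, $m_5\le\Lambda^Cr^4$. Therefore
\[
\|K_0*\omega^5\|_{L^\infty}\le C\big(m_5\|\omega\|_{L^\infty}\big)^{1/2}\le\Lambda^Cr .
\]
Together with \eqref{eq:far}, this shows that $q$ changes at a rate at most $\Lambda^Cr$ along any trajectory in $0.6\rho\le|x|\le\rho$. Since $\Lambda^Cr\ll\rho$, no trajectory starting in $|x|\le r$ reaches $|x|=0.9\rho$. \qed

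\begin{thebibliography}{99}

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P. Coiculescu. Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772, 2026.

\bibitem{Aref} H.~Aref. Motion of three vortices. \emph{Phys. Fluids}, 22:393--400, 1979.

\bibitem{vBE} B.~von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.}, 36:299--303, 1965.

\bibitem{BDS} Y.~Brenier, C.~De Lellis and L.~Sz\'ekelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.}, 305:351--361, 2011.

\bibitem{BCK} E.~Bru\`e, M.~Colombo and A.~Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934, 2024.

\bibitem{BV} T.~Buckmaster and V.~Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.}, 189:101--144, 2019.

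\bibitem{Cho} A.~Choffrut. $h$-principles for the incompressible Euler equations. \emph{Arch. Ration. Mech. Anal.}, 210:133--163, 2013.

\bibitem{Choi} H.~Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653, 2026.

\bibitem{Coi} M.~P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211, 2026.

\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

\bibitem{Del} J.-M. Delort. Existence de nappes de tourbillon en dimension deux. \emph{J. Amer. Math. Soc.}, 4:553--586, 1991.

\bibitem{DW} J.~Demmel and E.~Wiedemann. Global existence of admissible weak solutions for the incompressible Euler equations. arXiv:2612.15427, 2026.

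\bibitem{DM} R.~J. DiPerna and A.~J. Majda. Oscillations and concentrations in weak solutions of the incompressible fluid equations. \emph{Comm. Math. Phys.}, 108:667--689, 1987.

\bibitem{DG} J.~Dorsz and O.~Glass. On the control of the point vortex system by means of a single vortex. Preprint.

\bibitem{FLM} U.~S. Fjordholm, S.~Lanthaler and S.~Mishra. Statistical solutions of hyperbolic conservation laws: foundations. \emph{Arch. Ration. Mech. Anal.}, 226:809--849, 2017.

\bibitem{Gal} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100, 2026.

\bibitem{HQSZ} T.~Y. Hou, X.~Qin, P.~Song and W.~Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553, 2026.

\bibitem{ISG} D.~Iftimie, T.~C. Sideris and P.~Gamblin. On the evolution of compactly supported planar vorticity. \emph{Comm. Partial Differential Equations}, 24:1709--1730, 1999.

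\bibitem{LMP} S.~Lanthaler, S.~Mishra and C.~Par\'es-Pulido. Statistical solutions of the incompressible Euler equations. arXiv:1909.06615, 2019.

\bibitem{LL} E.~H. Lieb and M.~Loss. \emph{Analysis}. American Mathematical Society, second edition, 2001.

\bibitem{Lions} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}. Oxford University Press, 1996.

\bibitem{MP} C.~Marchioro and M.~Pulvirenti. Vortices and localization in Euler flows. \emph{Comm. Math. Phys.}, 154:49--61, 1993.

\bibitem{Mey} D.~Meyer. Long time confinement of multiple concentrated vortices. Preprint, 2025.

\bibitem{Shn} A.~Shnirelman. On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid. \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1999.

\bibitem{Sz} L.~Sz\'ekelyhidi Jr. Weak solutions to the incompressible Euler equations with vortex sheet initial data. \emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

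\bibitem{SW} L.~Sz\'ekelyhidi Jr. and E.~Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.}, 206:333--366, 2012.

\bibitem{TBM} S.~Thalabard, J.~Bec and A.~A. Mailybaev. From the butterfly effect to spontaneous stochasticity in singular shear flows. \emph{Commun. Phys.}, 3:122, 2020.

\bibitem{Weg} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B}, 44:9--15, 1981.

\bibitem{Yud} V.~I. Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{USSR Comput. Math. Math. Phys.}, 3:1407--1456, 1963.

\end{thebibliography}

\end{document}
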